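\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\lec}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Free-boundary flow with vorticity below $H^{2.5}$]{The free-boundary 3D incompressible Euler flow with vorticity below the $H^{2.5}$ threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local existence and uniqueness for the three-dimensional free-boundary Euler equations without surface tension, for rotational initial velocities that need not be Lipschitz. Under the Rayleigh-Taylor condition, it suffices that $u_0\in H^{s}$ with $s>9/4$ and that the vorticity is H\"older continuous, with exponent $1/3$ in an arbitrarily thin layer along the free boundary. If $s\geq 7/3$, any H\"older exponent is enough. The velocity belongs to $L^2_tC^{1+\beta}$ for some $\beta>0$. For $s=9/4$ we show that, in the presence of gravity, even an $L^1_tC^{1+\beta}$ bound fails.
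\end{abstract}
\maketitle

\section{Introduction}

We study the local solvability of the incompressible Euler equations
\begin{equation}\label{euler}
u_t+u\cdot\na u+\na p=-ge_3,\qquad \div u=0
\end{equation}
in the domain $\Omega(t)=\{(x,x_3)\in\TT^2\times\RR: 0<x_3<h(t,x)\}$, whose upper boundary is free and has no surface tension. The gravity $g\geq0$ is allowed to vanish.

Ebin \cite{E} showed that the problem may be ill-posed when the Rayleigh-Taylor condition fails. Under this condition, solutions in Sobolev spaces were constructed by Wu \cite{W} for irrotational data, and by Lindblad \cite{Lin} and Coutand and Shkoller \cite{CS1,CS2} in general; see \cite{ChL,SZ} for a~priori bounds. Building on \cite{KTV,KO}, Aydin, Kukavica, O\.za\'nski, and Tuffaha \cite{AKOT} constructed the Lagrangian flow for a flat initial surface and $u_0\in H^{2.5+\delta}$, with $\curl u_0\in H^{2+\delta}$ near the free boundary. In the Eulerian setting, the range $s>2.5$ was reached by Wang, Zhang, Zhao, and Zheng \cite{WZZZ}, and Ifrim, Pineau, Tataru, and Taylor \cite{IPTT} proved Hadamard well-posedness in the same range.

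If the vorticity is only known to lie in $H^{s-1}$, one cannot expect to go further, since the Euler equations are ill-posed for $s\leq2.5$ even without a boundary \cite{BL,Lu}. This obstruction comes from the vorticity, not from the surface waves, which disperse. For irrotational flows, Strichartz estimates allowed Alazard, Burq, and Zuily \cite{ABZ2} to reach $s>29/12$, and Ai \cite{A1} to reach $s>23/10$. See also \cite{A2} for an estimate without loss in two dimensions, and \cite{IPT} for recent work on rough global irrotational waves. For compressible fluids without a boundary, it is known that a better vorticity permits a rougher velocity \cite{DLMS,Wa}. We are not aware of any result for the three-dimensional rotational free-boundary problem with $s\leq2.5$.

Here we reach $s>9/4$ for rotational flows. The additional assumption is H\"older continuity of the vorticity, which is automatic when $s>2.5$.

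\subsection{The Eulerian and Lagrangian settings}
Set $\zeta=\p_xh$ and $N=(-\zeta,1)$, where $\p_x=(\p_1,\p_2)$. The boundary conditions are
\begin{equation}\label{bc}
u_3=0\ \text{ on }\{x_3=0\},\qquad p=0\ \text{ and }\ h_t=u\cdot N\ \text{ on }\{x_3=h\}.
\end{equation}
With $A=\na u=(\p_mu_k)_{k,m}$ and $G=\tr A^2$, the pressure is determined by
\begin{equation}\label{pressure}
\Delta p=-G,\qquad p|_{x_3=h}=0,\qquad \p_3p|_{x_3=0}=-g.
\end{equation}
The Rayleigh-Taylor condition requires $a=-\p_3p|_{x_3=h}$ to be positive. We write $\omega=\curl u$, $D_t=\p_t+u\cdot\na$, and $\hat u(x,x_3)=u(x,x_3h(x))$, the last being defined on $\Omega=\TT^2\times(0,1)$.

By a \emph{solution} on $[0,T]$ we mean a triple $(u,p,h)$ satisfying \eqref{euler}--\eqref{bc} such that $h$ is positive and Lipschitz, $u$ is bounded and continuous, $\na p\in L^\infty$, and $\na u\in L^1_TL^\infty$. A solution has a bi-Lipschitz particle map $\eta(t)\colon\Omega\to\Omega(t)$, given by $\eta_t=u\circ\eta$ and $\eta(0)=(x,x_3h_0(x))$. For $h_0=1$ and $g=0$, the triple $(u\circ\eta,p\circ\eta,\eta)$ solves the Lagrangian system of \cite{AKOT}. With $F=\na\eta$, we have $\det F=h_0$, and the Cauchy invariance states that
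\begin{equation}\label{cauchy}
\mathcal C=F^TF_t-F_t^TF=F^T\bigl((A-A^T)\circ\eta\bigr)F\quad\text{is independent of time.}
\end{equation}

\subsection{The main result}
Fix $\alpha\in(0,1/3]$ and
\[
s>s_\alpha=\frac32+\frac5{6+2\alpha}.
\]
Thus $s_{1/3}=9/4$, and $s_\alpha<7/3$ for every $\alpha>0$. Fix also any $\beta>0$ with $\beta\leq\min\{\alpha,1/10\}$ and $2\beta<s-s_\alpha$. We consider a divergence-free $u_0$, tangent to the bottom, such that $h_0\geq b$ and $a_0\geq b$ for some $b>0$, and
\begin{equation}\label{data}
\|u_0\|_{H^s}+\|h_0\|_{H^s\cap C^{1+\alpha}}+\|\omega_0\|_{C^\beta(\Omega(0))}+\|\omega_0\|_{C^\alpha(\Omega')}\leq K,
\end{equation}
where $\Omega'=\{h_0-b/4<x_3<h_0\}$. Both $\beta$ and $b$ may be taken arbitrarily small. Let $\chi=\chi(x_3)$ be a smooth cutoff, equal to $1$ near $x_3=1$, whose support is mapped by $\eta(0)$ into $\{x_3>h_0-b/10\}$.

\begin{thm}[Main result]\label{T1}
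For such data there exist $T,C>0$, depending only on $K,b,g,s,\alpha,\beta$, and $\chi$, and a unique solution of \eqref{euler}--\eqref{bc} on $[0,T]$. It satisfies $h\geq b/2$, $a\geq b/2$, and
\begin{align}\label{main}
\begin{split}
&\sup_{t\in[0,T]}\bigl(\|u\|_{H^s}+\|h\|_{H^s}+\|\omega\|_{C^\beta}+\|\na\eta\|_{C^\beta}\bigr)\\
&\qquad+\int_0^T\bigl(\|u\|_{C^{1+\beta}}^2+\|h\|_{C^{3/2+\beta}}^2+\|\chi\na\eta\|_{C^\alpha}^2\bigr)\,dt\leq C.
\end{split}
\end{align}
Moreover, $(\hat u,h)\in C_TH^{s'}$ for every $s'<s$, and among data satisfying the above bounds the solution depends continuously on the data in this topology.
\end{thm}

The data of \cite{AKOT} satisfy \eqref{data} with $\alpha=1/3$, and by uniqueness the two solutions agree while both exist. Keeping the flat surface and the vorticity of \cite{AKOT}, we may therefore replace $u_0\in H^{2.5+\delta}$ by $u_0\in H^{2.25+\delta}$. The next statement shows that Theorem~\ref{T1} is false for $s=9/4$.

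\begin{thm}[Optimality]\label{T2}
Let $g>0$, $T\in(0,1]$, and $\beta\in(0,1)$. There is a sequence of smooth irrotational data with $h_0=1$ and $a_0\geq g$, bounded in $H^{9/4}$, for which no sequence of solutions on $[0,T]$ has $\|\na h\|_{L^\infty}+\|u\|_{L^1_TC^{1+\beta}}$ bounded.
\end{thm}

Theorem~\ref{T2} does not exclude solutions in weaker classes for $s$ between the scaling exponent $2$ and $9/4$. We do not know whether $s_\alpha$ is optimal for $\alpha<1/3$.

\subsection{Sketch of the proof}
As in \cite{AKOT}, we regularize the data and show that the lifespan does not shrink. The $H^s$ norm is controlled by the time integral of
\[
\cB(t)=1+\|u\|_{C^{1+\beta}}+\|h\|_{C^{3/2+\beta}};
\]
compare the control parameters in \cite{ABZ2,IPTT}. We prove this in Step~3a, by reducing the problem to a dispersive equation on the surface in the manner of \cite{ABZ1,WZZZ}.

Since $\cB$ is not controlled by the $H^s$ norm, we estimate it in $L^2_t$ by a Strichartz inequality (Step~3b). The coefficients of the surface equation are too rough for a wave packet construction, for two different reasons. First, they contain surface waves. These oscillate in time along particle paths, and we remove them by a change of variables followed by a normal form. Integrating the coefficients along the flow is an idea of Ai \cite{A1,A2}; we integrate twice, and the errors are quadratic in $\cB$, hence integrable. Second, they contain a rotational part, which does not oscillate. We leave it in the transport term, where it is of class $C^{1+\alpha}$. This is why we do not pass to the full Lagrangian coordinates, in which it would appear in the metric with only $C^\alpha$ regularity.

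The $C^\alpha$ bound on the vorticity does not follow directly from its transport equation, as $\na u$ is only in $L^2_tC^\beta$. We obtain it from a H\"older version of the localized Cauchy invariance argument of \cite{KTV,KO,AKOT}. Uniqueness is proven in Section~\ref{sec_uni}, and Theorem~\ref{T2} in Section~\ref{sec_opt}.

\section{Proof of Theorem~\ref{T1}: existence}

Let $U=(V,U_3)=u|_{x_3=h}$, and set
\[
\cD=\p_t+V\cdot\p_x,\qquad \theta_i=N\cdot\p_iU\quad(i=1,2),\qquad E_r=1+\|u\|_{H^r(\Omega(t))}+\|h\|_{H^r}.
\]
We denote by $\Delta_j$ and $S_j=\sum_{k\leq j}\Delta_k$ the Littlewood-Paley operators in $x\in\TT^2$, with $\Delta_j$ supported in $2^{j-1}\leq|\xi|\leq2^{j+1}$ for $j\geq1$.
\medskip

\noindent\texttt{Step~1.} We approximate the data by smooth data.
\medskip

Let $h_0^\epsilon$ and $u_0^\epsilon$ be mollifications at scale $\epsilon$, and let $\chi_*(x_3)$ be smooth, equal to $0$ for $x_3\leq b/4$ and to $1$ for $x_3\geq b/2$. For a large constant $L$, the field
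\[
u^*=\chi_*\,u_0^\epsilon(\cdot-L\epsilon e_3)+(1-\chi_*)\,u_0^\epsilon(\cdot+2\epsilon e_3)
\]
is smooth on $\{0\leq x_3\leq h_0^\epsilon\}$. Its divergence is supported where $\chi_*'\neq0$ and tends to $0$ in $H^s$, while $u_3^*|_{x_3=0}\to0$ in $H^{s-1/2}$. In a fixed flat channel containing the domain, solve $\Delta\pi=\div u^*$ with $\p_3\pi=u^*_3$ on the bottom and $\pi=0$ on the top. The data $(u^*-\na\pi,h_0^\epsilon)$ are smooth and converge to $(u_0,h_0)$. They satisfy \eqref{data} with $K$ replaced by a constant independent of $\epsilon$ and with $\Omega'$ of thickness $b/8$. Their pressures are bounded in $C^{5/4}$ (see \eqref{pbounds}), so they converge in $C^1$ after flattening. Hence $h,a\geq3b/4$ at $t=0$ for small $\epsilon$. We omit $\epsilon$ until Step~4.
\medskip

\noindent\texttt{Step~2.} We solve the equations for the smooth data.
\medskip

We use the classical local theory in the following form. Smooth data with $h_0,a_0>0$ give rise to a smooth solution on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$, then on this interval either some $E_r$ is unbounded or $\inf\min\{h,a\}=0$. See \cite{Lin,CS1,CS2}, and \cite[Theorems~1.1 and~1.2]{WZZZ} for graphs over a flat bottom. The last reference is written for $x\in\RR^2$ and $g=1$; we use its periodic version, in which $g$ matters only through the Rayleigh-Taylor condition.
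\medskip

\noindent\texttt{Step~3.} We bound $T_{\max}$ from below, uniformly in $\epsilon$.
\medskip

Let $s_1\geq9/4+2\beta$ and $T<\min\{1,T_{\max}\}$, and assume that on $[0,T]$
\begin{equation}\label{boot}
E_{s_1}\leq M,\qquad h,a\geq b/2,\qquad \int_0^T\cB^2\,dt\leq1.
\end{equation}
Implicit constants may depend on $M,K,b,g,\chi$, and the exponents, but never on $\cB$.
\medskip

\noindent\texttt{Step~3a.} In Section~\ref{sec_3a} we prove that, for $s_1\leq r\leq s_1+1/2$,
\begin{equation}\label{3a}
\sup_{[0,T]}E_r\lec E_r(0).
\end{equation}

\noindent\texttt{Step~3b.} In Section~\ref{sec_3b} we prove that, if $s_1\leq s\leq s_1+1/2$, then
\begin{equation}\label{3b}
\|\cB\|_{L^2(0,T)}\lec T^{1/2}+\sum_{j\geq1}2^{j\beta}\min\bigl\{T^{1/2}2^j,\ j^{1/2}2^{j(s_\alpha-s)}\bigr\}.
\end{equation}

Given these estimates, choose $s_1<s$ as in Step~3b. If $(\hat u,h)(t)$ is within distance $1$ of its initial value in $H^{s_1}$ and $h\geq b/2$, then $E_{s_1}(t)\leq M_0$, with $M_0$ depending only on the data bounds (see Section~\ref{sec_pre} for the equivalence of norms). Take $M=2M_0$. While \eqref{boot} holds, $(\hat u,h)$ is bounded in $H^s$ by \eqref{3a}, and $\p_t(\hat u,h)$ is bounded in $L^2$ by the equations and \eqref{pbounds}. By interpolation, $(\hat u,h)$ is H\"older continuous in time with values in $H^{s_1}$. Also $|\cD h|\lec1$ and $|\cD a|\lec\cB$ by \eqref{pbounds}, and the right side of \eqref{3b} tends to $0$ with $T$. Hence there is $T_0>0$, independent of $\epsilon$, such that all the inequalities in \eqref{boot} improve when $T\leq T_0$. By continuity, they hold for all $T<\min\{T_0,T_{\max}\}$. Applying \eqref{3a} successively with $s_1=s,s+1/2,\ldots$, we find that every $E_r$ is bounded on this interval, so $T_{\max}>T_0$.
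\medskip

\noindent\texttt{Step~4.} We let $\epsilon\to0$.
\medskip

The solutions satisfy \eqref{main} on $[0,T_0]$ uniformly, by Step~3, \eqref{low}, and \eqref{etaalpha}. By \eqref{pbounds}, $p$ is bounded in $L^\infty_tC^{5/4}$ and $p_t$ in $L^2_tL^\infty$. Along a subsequence, $(\hat u,h)$ converges in $C_{T_0}H^{s'}$ for all $s'<s$, and the flattened pressure and $\eta$ converge in $C_{T_0}C^1$. The limit is a solution satisfying \eqref{main} and $h,a\geq b/2$. From \eqref{pbounds} it also inherits the bounds
\begin{equation}\label{limit}
\|\na p\|_{C^{1/4}}\lec1,\qquad \|\na u\|_{L^\infty}+\|\na p\|_{C^{1/2}}\leq\bar\cB,\qquad |D_tp|\leq\bar\cB\,(h-x_3),
\end{equation}
where $\bar\cB\in L^2(0,T_0)$ is a multiple of a weak limit of the functions $\cB$. The same compactness argument, combined with uniqueness, gives continuous dependence. It remains to verify Steps~3a and~3b.

\subsection{Preliminary estimates}\label{sec_pre}

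\subsubsection{H\"older estimates}
The Sobolev embeddings, the equation $F_t=(A\circ\eta)F$, and \eqref{cauchy} give
\begin{equation}\label{low}
\|u\|_{C^{3/4+\beta}}+\|h\|_{C^{5/4+\beta}}+\|A\|_{L^{12/(1-2\beta)}}+\|F^{\pm1}\|_{C^\beta}+\|\omega\|_{C^\beta}\lec1.
\end{equation}
If $\Delta f=\div f_1+f_0$ and $f$ vanishes on the top, the Schauder estimate (see \cite[Section~8.11]{GT}) reads
\[
\|f\|_{C^{1+\nu}}\lec\|f_1\|_{C^\nu}+\|f_0\|_{L^{3/(1-\nu)}}+\|\p_3f|_{x_3=0}\|_{C^\nu},\qquad 0<\nu\leq1/4+\beta.
\]
For larger $\nu<1$, freezing the coefficients gives the same bound with the extra term $\|h\|_{C^{1+\nu}}\|\na f\|_{L^\infty}$. We apply this to \eqref{pressure} with $\nu=1/4+\beta$ and $\nu=1/2+\beta$. We also apply it with $\nu=\beta$ to
\[
\Delta D_tp=\p_i(\p_iu_k\p_kp)+3\p_k(\p_iu_k\p_ip)+2\tr A^3,
\]
where $D_tp=0$ on the top and $\p_3D_tp=\p_3u\cdot\na p$ on the bottom. This yields
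\begin{equation}\label{pbounds}
\|\na p\|_{C^{1/4+\beta}}\lec1,\qquad \|\na p\|_{C^{1/2+\beta}}+\|\na D_tp\|_{L^\infty}+\|D_t\na p\|_{L^\infty}\lec\cB.
\end{equation}

For a compactly supported vector field $f$ on a closed half-space with normal $n$, the H\"older seminorms satisfy
\begin{equation}\label{schauder}
[\na f]_\nu\lec[\div f]_\nu+[\curl f]_\nu+[\na_{\rm tan}(n\cdot f)|_{\rm boundary}]_\nu,\qquad 0<\nu<1.
\end{equation}
This is the Schauder estimate for $\Delta f=\na\div f-\curl\curl f$, viewed as a Dirichlet problem for $n\cdot f$ and then as a Neumann problem for the tangential components. Flattening the boundary, freezing the coefficients, and using \eqref{low}, we obtain $\|u\|_{C^{1+\beta}}\lec1+\|\theta\|_{C^\beta}$. Therefore
\begin{equation}\label{Bsum}
\cB\lec1+\sum_{j\geq1}2^{j\beta}\bigl(\|\Delta_j\theta\|_{L^\infty}+2^{j/2}\|\Delta_j\zeta\|_{L^\infty}\bigr).
\end{equation}

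\subsubsection{Products and operators}
We write $\la=2^j$, where $j\geq10$, and
\[
\varepsilon_j=\min\{2^{-j/4},\ \cB\,2^{-j/2}\}.
\]
We call $f$ a \emph{coefficient} if $\|f\|_{C^{1/4}}\lec1$ and $\|f\|_{C^{1/2}}\lec\cB$. In that case
\begin{equation}\label{modulus}
|f(X)-f(X')|\lec\varepsilon_j\langle\la(X-X')\rangle.
\end{equation}
Both $\zeta$ and $\na p$ are coefficients. Let $\sigma\in\{2,\infty\}$ and $0<\nu\leq1$. Bony's decomposition \cite[Chapter~2]{BCD} gives
\begin{align}\label{prod1}
\begin{split}
\|\Delta_j(ff')-f\Delta_jf'\|_{L^\sigma}&\lec\|f\|_{C^\nu}\sum_{k\geq j-5}2^{-k\nu}\|\Delta_kf'\|_{L^\sigma}\\
&\quad+\max_{k\leq j+5}\|S_kf'\|_{L^\infty}\sum_{|k-j|\leq5}\|\Delta_kf\|_{L^\sigma}.
\end{split}
\end{align}
If $f$ and $f'$ are both coefficients, it also gives
\begin{equation}\label{prod2}
\|\Delta_j(ff')-f\Delta_jf'-f'\Delta_jf\|_{L^\sigma}\lec\varepsilon_j\sum_{k\geq j-5}\|\Delta_k(f,f')\|_{L^\sigma}.
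\end{equation}

Let $\kappa=\na p|_{x_3=h}=-aN$. This coefficient ranges in a compact subset of $\{\kappa_3<0\}$, and $a$ and $\zeta$ are smooth functions of it. For a smooth symbol $m(\kappa,\xi)$ that equals a constant for large $\xi$, let $\Op_j(m)$ be the operator with left symbol $m(\kappa(t,x),\xi/\la)$. Up to a multiple of the identity, its kernel is $\la^2\check m(\kappa(t,x),\la(x-x'))$, with $\check m$ Schwartz in the second variable. In the operator norms of $L^2$ and $L^\infty$,
\begin{align}\label{calc}
\begin{split}
&\Op_j(m)=O(1),\qquad [\Op_j(m),f]=O(\la^{-1}\|\p_xf\|_{L^\infty}),\\
&\Op_j(m)\Op_j(m')-\Op_j(mm')=O(\varepsilon_j),\qquad \Op_j(m)^*-\Op_j(\bar m)=O(\varepsilon_j),\\
&[\cD,\Op_j(m)]=O(\|\p_xV\|_{L^\infty}+\|\cD\kappa\|_{L^\infty})=O(\cB).
\end{split}
\end{align}
The first two lines follow from Schur's test and \eqref{modulus}. For the third, note that if an operator has kernel $\mathcal K$, then its commutator with $\cD$ has kernel $(\p_t+V(x)\cdot\p_x+V(x')\cdot\p_{x'}+\div V(x'))\mathcal K$.

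\subsubsection{Flattening}
Near the top we use the coordinates $(x,z)$ with $z=x_3-h$. From now on $\p_x$ and $\Delta_j$ act at fixed $z$, so the Eulerian gradient is $(\p_x-\zeta\p_z,\p_z)$. Since $s_1-1>1$, multiplication by $\zeta$ is bounded on $H^m(\TT^2)$, and hence on $H^m=L^2_zH^m_x\cap H^m_zL^2_x$, for $0\leq m\leq s_1-1$. A bi-Lipschitz map preserves $H^m$ for $m\leq1$. By the chain rule, both this change of variables and $u\mapsto\hat u$ therefore preserve $H^m$ for $0\leq m\leq s_1$.

Let $\chi_0$ be a smooth function of $x_3-S_{j_0}h$, with $j_0$ large and fixed, equal to $1$ for $z\geq-b/8$ and to $0$ for $z\leq-b/4$. On the half-space $z\leq0$ define
\[
\tilde u=\chi_0u,\quad \tilde A=\na\tilde u,\quad \tilde\omega=(\div\tilde u,\curl\tilde u),\quad \tilde p=\chi_0p,\quad w=\na\tilde p,\quad \tilde G=-\Delta\tilde p,
\]
and set $\|f\|_\sigma=\sup_{z\leq0}\|f(\cdot,z)\|_{L^\sigma}$. To treat both values of $\sigma$ at once, we write
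\[
d_j=c_j2^{-j(r-3/2)}E_r\quad\text{if }\sigma=2,\qquad d_j=2^{-j\beta}\cB\quad\text{if }\sigma=\infty.
\]
Here $(c_j)$ is a sequence in the unit ball of $\ell^2$ that may depend on $t$ and change from line to line. In this sense $\sum_{k\geq j-5}d_k\lec d_j$.

The Sobolev product rules and interior regularity for $p$ give $\|\tilde G\|_{H^{r-1}}\lec\cB E_r$, $\|\tilde G\|_{H^{r-3/2}}\lec E_r$, and $\|\tilde G\|_{C^\beta}\lec\cB^2$. The trace inequality $\|\Delta_jf\|_2\lec c_j2^{-j(m-1/2)}\|f\|_{H^m}$, valid for $m>1/2$, then shows that
\begin{equation}\label{sizes}
\|\Delta_j(\tilde A,\p_xV,\theta)\|_\sigma+\la^{1/2}\|\Delta_j\zeta\|_\sigma\lec d_j,\qquad \|\Delta_j\tilde G\|_\sigma\lec\cB d_j,\qquad \|\Delta_j\tilde G\|_2\lec\la^{1/2}d_j.
\end{equation}
Taking $r=s_1$ and using Bernstein's inequality, we also get
\begin{equation}\label{sizes2}
\|S_j(\tilde A,\p_xV)\|_\infty+\la^\beta\|\Delta_j\theta\|_\infty+\la^{1/2+\beta}\|\Delta_j\zeta\|_\infty\lec\la^{1/2}\varepsilon_j.
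\end{equation}

\subsection{Proof of Step~3a}\label{sec_3a}
Define the symbols
\[
\ell=\bigl(|N|^2|\xi|^2-(\zeta\cdot\xi)^2\bigr)^{1/2},\qquad \mu=\frac{i\zeta\cdot\xi+\ell}{|N|^2},\qquad \mathsf k=(i\xi-\zeta\mu,\mu),
\]
and note that $N\cdot\mathsf k=\ell$. Fix a point $(x_0,z_0)$. We freeze $\zeta$ at $\zeta^0=\zeta(x_0)$ and write $\na^0=(\p_x-\zeta^0\p_z,\p_z)$.

Suppose that $f,f_0,f_1$ are bounded and smooth in $z\leq0$, have horizontal frequencies in $\la/2\leq|\xi|\leq2\la$, and satisfy $\na^0\cdot\na^0f=f_0+\na^0\cdot f_1$. For any Fourier multiplier $n=n(\xi/\la)$ with a smooth symbol, we claim that
\begin{equation}\label{green}
\bigl|n\bigl(\na^0f-\mathsf ke^{z\mu}f|_{z=0}\bigr)(x_0,z_0)\bigr|\lec\iint\frac{\la^2\,(\la^{-1}|f_0|+|f_1|)}{\langle\la(x-x_0)\rangle^{5}}\,dx\,d\varpi(z),
\end{equation}
where $d\varpi$ is the unit mass at $z_0$ plus $\la e^{-c\la|z-z_0|}dz$. Indeed, at frequency $\xi$ the Dirichlet Green function is
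\[
\frac1{2\ell}\Bigl(e^{\mu z+\bar\mu z'}-1_{z<z'}\,e^{\mu(z-z')}-1_{z>z'}\,e^{\bar\mu(z'-z)}\Bigr).
\]
It vanishes at $z'=0$, so $\na^0$ can be moved off $f_1$ without a boundary term. Its mixed derivative in $z,z'$ produces the point mass. The remaining terms are smooth symbols at scale $\la$ that decay like $e^{-c\la|z-z'|}$, which gives \eqref{green}.

\subsubsection{Pressure estimates}
We show that, on the surface,
\begin{equation}\label{DN}
\|\Delta_j(N\cdot\p_i\kappa)-\la\Op_j(\gamma^2)\Delta_j\zeta_i\|_\sigma\lec\cB d_j,\qquad i=1,2.
\end{equation}
Here $\gamma(\kappa,\xi)$ is smooth, positive, even in $\xi$, equal to $(a\ell)^{1/2}$ for $1/10\leq|\xi|\leq10$, and equal to $1$ for large $\xi$.

Write $w=(w',w_3)$ and $w^0=w(x_0,z_0)$. We use a frozen version of Alinhac's good unknown \cite{Al}, namely $f=\Delta_j\tilde p-w_3^0\Delta_jh$, together with the errors
\[
R'=\Delta_j(\zeta w_3)-\zeta^0\Delta_jw_3-w_3^0\Delta_j\zeta,\qquad R_3=\Delta_j(\zeta\cdot w')-\zeta^0\cdot\Delta_jw'-(w^0)'\cdot\Delta_j\zeta.
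\]
Apply $\Delta_j$ to the identities $w=(\p_x\tilde p-\zeta w_3,\p_z\tilde p)$ and $\p_x\cdot w'+\p_z(w_3-\zeta\cdot w')=-\tilde G$. This gives
\[
\Delta_jw=\na^0f-(R',0),\qquad \na^0\cdot\na^0f=-\Delta_j\tilde G+\na^0\cdot(R',R_3),\qquad f|_{z=0}=-w_3^0\Delta_jh.
\]
By \eqref{modulus},
\[
|(R',R_3)|\lec|\Delta_j(\zeta w)-\zeta\Delta_jw-w\Delta_j\zeta|+\varepsilon_j\langle\la(x-x_0,z-z_0)\rangle\,|\Delta_j(\zeta,w)|.
\]
We use \eqref{green} with $n=i\xi_i/\la$, take the norm in $(x_0,z_0)$, and apply \eqref{prod2}. The result is
\begin{equation}\label{wrep}
\|\p_i\Delta_jw+w_3\,(\mathsf ke^{z\mu})\Delta_j\zeta_i\|_\sigma\lec\|\Delta_j\tilde G\|_\sigma+\la\varepsilon_j\sum_{k\geq j-5}\|\Delta_k(\zeta,w)\|_\sigma,
\end{equation}
where $\mathsf ke^{z\mu}$ now stands for the operator with this left symbol.

Take $\sigma=2$, multiply by $\la^{r-2}$, and sum in $\ell^2$. Since $\varepsilon_j\leq\la^{-1/4}$, the terms with $w$ on the right are absorbed for large $j$, while low frequencies are controlled by \eqref{pbounds}. Thus $\la^{1/2}\|\Delta_jw\|_2\lec d_j$. The same bound for $\sigma=\infty$ is contained in \eqref{pbounds}. Using now $\varepsilon_j\leq\cB\la^{-1/2}$, we see that the right side of \eqref{wrep} is $O(\cB d_j)$. Finally, \eqref{prod1} with $\nu=1/2$ gives $\Delta_j(N\cdot\p_i\kappa)=N\cdot\p_i\Delta_j\kappa+O(\cB d_j)$. As $w=\kappa$, $w_3=-a$, and $N\cdot\mathsf k=\ell$ at $z=0$, we obtain \eqref{DN}.

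\subsubsection{Div-curl estimates}
We show that
\begin{equation}\label{coerc}
E_r\lec1+\|h\|_{H^r}+\|\theta\|_{H^{r-3/2}}+\|\omega\|_{H^{r-1}},
\end{equation}
and that, for a matrix symbol $m$ independent of $j$,
\begin{equation}\label{Vrep}
\|\la\Delta_jV-\Op_j(m)\Delta_j\theta\|_\infty\lec\sup_{z\leq0}e^{c\la z/2}\|\Delta_j\tilde\omega(\cdot,z)\|_{L^\infty}+\cB^2\la^{-1/2}.
\end{equation}

Let $v=\Delta_j\tilde u$ and $N^0=N(x_0)$. Denote by $R$ any linear combination of terms $\Delta_j(\zeta f')-\zeta^0\Delta_jf'$, where $f'$ is an entry of $\tilde A$ or $\p_xV$. Then
\[
\na^0v=\Delta_j\tilde A+R,\qquad (\na^0\cdot v,\na^0\times v)=\Delta_j\tilde\omega+R,\qquad \p_x(N^0\cdot v)|_{z=0}=\Delta_j\theta+R.
\]
The function $f=N^0\cdot v$ satisfies $\na^0\cdot\na^0f=\na^0\cdot f_1$ with $f_1=N^0(\na^0\cdot v)+N^0\times(\na^0\times v)$, so \eqref{green} applies to it. On each plane $z={\rm const}$, the two-dimensional divergence and curl of the tangential part of $v$, as well as its normal derivative, are linear combinations of $\na^0f$, $\na^0\cdot v$, and $\na^0\times v$. Hence $\na^0v$ and $\la v$ are obtained from these three quantities by multipliers $n(\xi/\la)$.

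It follows from \eqref{green}, \eqref{modulus}, \eqref{prod1}, and \eqref{sizes2} that $\Delta_j\tilde A(\cdot,z)$ and $\la\Delta_jV$ have the form $\Op_j(m)\Delta_j\theta$, with symbols bounded uniformly in $z$, up to an error of norm at most a multiple of
\begin{equation}\label{err}
\|\Delta_j\tilde\omega\|_\sigma+\varepsilon_j\sum_{k\geq j-5}\bigl(\|\Delta_k(\tilde A,\p_xV)\|_\sigma+2^{k/2}\|\Delta_k\zeta\|_\sigma\bigr).
\end{equation}
For $\sigma=\infty$ and $z_0=0$, keeping the exponential weight in $d\varpi$, this gives \eqref{Vrep}. All the operators involved preserve real functions.

For $\sigma=2$, we absorb the terms with $\tilde A$ and $\p_xV$ in \eqref{err} as before. Thus $\|A|_{x_3=h}\|_{H^{r-3/2}}$ is bounded by the right side of \eqref{coerc}. Now $\Delta\tilde A$ is a combination of second derivatives of $\tilde\omega$. Extending $\tilde\omega$ beyond the domain and inverting the Laplacian there, we write $\tilde A$ as a harmonic function plus a term of size $\|\tilde\omega\|_{H^{r-1}}\lec1+\|\omega\|_{H^{r-1}}$ in $H^{r-1}$. On a domain with $H^{s_1}$ boundary, $s_1>2$, the harmonic extension maps $H^{m-1/2}$ to $H^m$ for $1\leq m\leq s_1$; see \cite[Appendix]{SZ}. With $m=r-1$, this bounds $\tilde u$ in $H^r$. For $(1-\chi_0)u$ we use the div-curl inequality in a flat channel \cite{BB}, and \eqref{coerc} follows.

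\subsubsection{Tangential estimates}
Differentiating $\cD h=U_3$ and $\cD U=-\kappa-ge_3$, we get
\[
\cD\zeta=\theta,\qquad \cD\theta_i=-N\cdot\p_i\kappa-2\theta\cdot\p_iV.
\]
We apply $\Delta_j$ and estimate its commutator with $\cD$ by \eqref{prod1}, with $f=V$ and $\nu=1$. The usual product estimate gives $\|\Delta_j(\theta\cdot\p_iV)\|_\sigma\lec\cB d_j$. Together with \eqref{sizes} and \eqref{DN}, this yields
\begin{equation}\label{system}
\la^{1/2}\|\cD\Delta_j\zeta-\Delta_j\theta\|_\sigma+\|\cD\Delta_j\theta+\la\Op_j(\gamma^2)\Delta_j\zeta\|_\sigma\lec\cB d_j.
\end{equation}
Set $P=\Op_j(\gamma)$ and $\Psi=\Delta_j\theta+i\la^{1/2}P\Delta_j\zeta$. The operator $P$ preserves real functions, and by \eqref{calc} it has a bounded inverse for large $j$. Hence, for such $j$,
\begin{equation}\label{Psi}
\|\Psi\|_\sigma\approx\|\Delta_j\theta\|_\sigma+\la^{1/2}\|\Delta_j\zeta\|_\sigma,\qquad \|(\cD-i\la^{1/2}P)\Psi\|_2\lec\cB d_j.
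\end{equation}
Since $\la^{1/2}(P-P^*)$ and $\div V$ are $O(\cB)$, we get $\frac d{dt}\|\Psi\|_2\lec\cB d_j$. Integrating and summing in $j$,
\begin{equation}\label{energy}
\|h(t)\|_{H^r}+\|\theta(t)\|_{H^{r-3/2}}\lec E_r(0)+\int_0^t\cB E_r\,dt'.
\end{equation}
The norm $\|\omega(t)\|_{H^{r-1}}$ obeys the same bound. To see this, extend $u$, $\omega_0$, and $A\omega$ by Stein's operator, and apply to $D_t\omega=A\omega$ the standard transport estimate \cite[Chapters~2 and~3]{BCD}
\[
\frac d{dt}\|f\|_{H^m}\lec\|D_tf\|_{H^m}+\|\na u\|_{L^\infty}\|f\|_{H^m}+\|\na u\|_{H^m}\|f\|_{L^\infty},\qquad m>0.
\]
Now \eqref{coerc}, \eqref{energy}, and Gronwall's lemma give \eqref{3a}.

\subsection{Proof of Step~3b}\label{sec_3b}
By Step~3a, $E_s\lec1$. Put $\Lambda=\la^{3/2-s}$, so that
\begin{equation}\label{start}
\|\Psi\|_2\lec\Lambda,\qquad \|(\cD-i\la^{1/2}P)\Psi\|_2\lec\cB\Lambda.
\end{equation}
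The first entry of the minimum in \eqref{3b} comes from Bernstein's inequality. In view of \eqref{Bsum} and \eqref{Psi}, it thus suffices to prove that, for large $j$,
\begin{equation}\label{str}
\|\Psi\|_{L^2_TL^\infty}\lec j^{1/2}\delta^{-1}\Lambda,\qquad\text{where }\delta=\la^{-5/(6+2\alpha)}.
\end{equation}
The number $\delta$ is the width of a wave packet that remains coherent for the time $\tau=\la^{3/2}\delta^2$. Since $\alpha\leq1/3$,
\begin{equation}\label{scales}
\delta\leq\la^{-3/4},\qquad \tau\leq1,\qquad \la\delta^{1+\alpha}=\tau^{-1},\qquad \la^{-1/4}+\la^{-\alpha/2-1/8}\lec\delta^\alpha.
\end{equation}
We write $\osc f=\sup_{|x-x'|\leq\delta}|f(x)-f(x')|$, and $o(1)$ refers to $j\to\infty$, uniformly in time. Let $\Pi_k=\psi(2^{-k}\xi)$, where $\psi$ is a smooth radial cutoff equal to $1$ for $1/3\leq|\xi|\leq3$ and supported in $1/4\leq|\xi|\leq4$.

\subsubsection{The Cauchy invariance}
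We first show that
\begin{equation}\label{etaalpha}
Z(t):=\|\chi F\|_{C^\alpha(\Omega)}\lec\cB(t).
\end{equation}
For two points $X,X'\in\Omega$ at distance $d$, write $\{f\}=f(X)-f(X')$, and evaluate all other factors at $X$. Since $|F_t|\lec\cB$, the identity \eqref{cauchy} gives
\[
\p_t\bigl(F^T\{F\}-\{F\}^TF\bigr)=\{\mathcal C\}+O(\cB|\{F\}|).
\]
Multiply by $\chi(X)$ and integrate in time. We have $\chi\{F\}=\{\chi F\}+O(d)$, while $\chi\mathcal C$ and $F(0)$ are bounded in $C^\alpha$ by \eqref{data}. Hence
\[
|F^T\{\chi F\}-\{\chi F\}^TF|\lec d^\alpha\Bigl(1+\int_0^t\cB Z\,dt'\Bigr).
\]
Taking differences in $\det F=h_0$, and in the identities $(N\circ\eta)\cdot Fe_i=0$ on $\{x_3=1\}$, we also get
\[
|\tr(F^{-1}\{\chi F\})|\lec d^\alpha(1+d^\beta Z),\qquad |(N\circ\eta)\cdot\{\chi F\}e_i|\lec d^\alpha\cB\quad(i=1,2).
\]

Consider a ball of small radius $r_0$, centered at $X_0$, that is either interior or centered on $\{x_3=1\}$. On it we may replace $F$ and $N\circ\eta$ in these three inequalities by their values $F_0$ and $N_0$ at $X_0$, at the cost of $Cd^\alpha r_0^\beta Z$, by \eqref{low}. Let $\varphi$ be a cutoff to the ball, and apply \eqref{schauder} to the field $Y\mapsto(\varphi\chi\eta)(X_0+F_0^{-1}Y)$. Its gradient is $\varphi\chi FF_0^{-1}$ plus a Lipschitz term, and in the boundary case its domain is a half-space with normal $N_0$. The three inequalities therefore control its curl, its divergence, and the boundary term. Covering the support of $\chi$ by such balls, we obtain
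\[
Z\leq C_{r_0}+C\cB+C\int_0^t\cB Z\,dt'+Cr_0^\beta Z.
\]
We absorb the last term. Gronwall's lemma and \eqref{boot} give $\int_0^T\cB Z\,dt\lec1$, and \eqref{etaalpha} follows.

By \eqref{cauchy} and \eqref{etaalpha}, the $C^\alpha$ norm of $\omega$ is $O(\cB)$ in a layer of fixed thickness along the surface. Thus \eqref{Vrep} becomes
\begin{equation}\label{Vstructure}
\|\Delta_kV-2^{-k}\Op_k(m)\Delta_k\theta\|_\infty\lec\cB^22^{-k(1+\alpha)}.
\end{equation}
In the rest of this section all functions are defined on the surface, and $\na$ is the two-dimensional gradient.

\subsubsection{A change of variables}
We subtract the displacement caused by short surface waves, namely
\[
\varrho=\sum_{k>j/2}\varrho_k,\qquad \varrho_k=2^{-k}\Pi_k\Op_k(m)\Delta_k\zeta.
\]
By \eqref{sizes2}, $\|\na\varrho_k\|_\infty\lec2^{-k\beta}\varepsilon_k$. Hence $\na\varrho$ is a coefficient and
\begin{equation}\label{rho}
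\|\na\varrho\|_\infty\lec\min\{\la^{-1/8},\ \cB\la^{-1/4}\}.
\end{equation}
So $y=x-\varrho(t,x)$ is a change of variables, in which $\cD=\p_t+W\cdot\na_y$ with $W=V-\cD\varrho$. We claim that
\begin{equation}\label{W}
\|W\|_\infty+\|\na_yW\|_\infty\lec\cB^2,\qquad \osc\na_yW\lec\cB^2\delta^\alpha.
\end{equation}
Write
\[
W=S_{j/2}V+\sum_{k>j/2}W_k-\sum_{k>j/2}(V-S_kV)\cdot\na\varrho_k,\qquad W_k=\Delta_kV-(\p_t+S_kV\cdot\na)\varrho_k.
\]
The gradient of the first term is $O(\cB)$ and has oscillation $O(\cB\la^{1/2}\delta)=O(\cB\la^{-1/4})$. The $k$-th term of the last sum is $O(\cB^22^{-3k/2})$ and has gradient $O(\cB^22^{-k/2})$, so this sum has gradient $O(\cB^2\la^{-1/4})$. By \eqref{calc}, \eqref{system} with $\sigma=\infty$, and \eqref{Vstructure}, we have $\|W_k\|_\infty\lec\cB^22^{-k(1+\alpha)}$. Since $W_k$ has frequencies $O(2^k)$, the middle sum is $O(\cB^2)$ in $C^{1+\alpha}$, and its gradient is $O(\cB^2\la^{-\alpha/2})$. By \eqref{scales}, this proves \eqref{W} with $\na_x$ in place of $\na_y$. Finally, by \eqref{rho},
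\[
|\na_yW-\na_xW|\lec|\na_xW||\na\varrho|\lec\cB\cdot\cB\la^{-1/4}+\cB^2\la^{-\alpha/2}\cdot\la^{-1/8}\lec\cB^2\delta^\alpha.
\]

Next, let $J=I-\na\varrho(x)$. By \eqref{modulus},
\[
x-x'=J^{-1}(y-y')+O\bigl(\varepsilon_j|y-y'|\langle\la(y-y')\rangle\bigr),
\]
and the Jacobians at $x$ and $x'$ differ by $O(\varepsilon_j\langle\la(y-y')\rangle)$. Inserting this into the kernel, we see that an operator with symbol $m'(\kappa,\xi)$ becomes, up to $O(\varepsilon_j)$, the operator with symbol $m'(\kappa,J^T\xi)$.

From now on we work in the variable $y$. We enlarge the parameter to $\tilde\kappa=(\kappa,\na_x\varrho)$ and let $P=\Op_j(\tilde\gamma)$, where $\tilde\gamma(\tilde\kappa,\xi)=\gamma(\kappa,J^T\xi)$. Since $\la^{1/2}\varepsilon_j\leq\cB$, the bounds \eqref{start} remain true. So does \eqref{calc}, with $O(\cB^2)$ in its last line, because $\cD\na_x\varrho=\na_x(V-W)+O(\cB)$.

\subsubsection{A normal form}
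We now remove from $\tilde\kappa$ the frequencies above $\la^{2/3}$. Let $l=\lceil2j/3\rceil$, and define, using operators in the variable $x$,
\[
\kappa^\flat=\Bigl(S_l\kappa,\sum_{j/2<k\leq l}\na\varrho_k\Bigr),\qquad Y=-\Bigl((1-S_l)U,\ \sum_{k>l}2^{-2k}\na\Pi_k\Op_k(m\gamma^{-2})\Delta_k\theta\Bigr).
\]
By \eqref{low}, \eqref{pbounds}, and \eqref{sizes2},
\begin{equation}\label{Y}
\|\tilde\kappa-\kappa^\flat\|_\infty\lec\varepsilon_l\lec\cB\la^{-1/3},\qquad \|Y\|_\infty\lec\min\{\la^{-1/2-2\beta/3},\cB\la^{-2/3}\},\qquad \|\na Y\|_\infty\lec\cB.
\end{equation}
Moreover,
\begin{equation}\label{DY}
\tilde\kappa-\kappa^\flat=\cD Y+O(\cB^2\la^{-2/3}).
\end{equation}
For the first component, this follows from $\cD U=-\kappa-ge_3$ and $[S_l,\cD]U=O(\cB^22^{-l})$. For the second, \eqref{calc} and \eqref{system} show that $\cD$ applied to the $k$-th term of $Y$ equals $\na\varrho_k+O(\cB^22^{-k})$.

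Let $P^\flat$ be the operator with left symbol $\Gamma(t,y,\xi/\la)$, where $\Gamma(t,y,\xi)=\tilde\gamma(\kappa^\flat,\xi)$, and let $Q=\Op_j(\p_{\tilde\kappa}\tilde\gamma)$. Taylor's formula, \eqref{Y}, and \eqref{DY} give
\[
P-P^\flat=O(\cB\la^{-1/3}),\qquad P-P^\flat=(\cD Y)\cdot Q+O(\cB^2\la^{-2/3}).
\]
Set $\Psi^*=\Psi-i\la^{1/2}Y\cdot Q\Psi$ and $\mathcal L=\cD-i\la^{1/2}P$. Then
\begin{align*}
(\cD-i\la^{1/2}P^\flat)\Psi^*&=(1-i\la^{1/2}Y\cdot Q)\mathcal L\Psi-i\la^{1/2}Y\cdot[\mathcal L,Q]\Psi-\la[P,Y]\cdot Q\Psi\\
&\quad+i\la^{1/2}\bigl(P-P^\flat-(\cD Y)\cdot Q\bigr)\Psi+\la(P-P^\flat)Y\cdot Q\Psi.
\end{align*}
In the first two terms we use $\la^{1/2}Y=o(1)$ and $[\mathcal L,Q]=O(\cB^2)$. In the third we use $\la[P,Y]=O(\cB)$, and in the last $Y=O(\cB\la^{-2/3})$. We obtain
\begin{equation}\label{star}
\|(\cD-i\la^{1/2}P^\flat)\Psi^*\|_2\lec\cB^2\Lambda,\qquad \|\Psi^*-\Psi\|_\sigma=o(1)\|\Psi\|_\sigma.
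\end{equation}
We have $\na_x\kappa^\flat=O(\cB\la^{1/3})$, $\na_x^2\kappa^\flat=O(\cB\la)$, and $\osc\na\varrho\lec\cB\delta^{1/2}$. Hence $\Gamma$ and all its $\xi$-derivatives satisfy
\begin{equation}\label{Gamma}
|\na_y\Gamma|\lec\cB\la^{1/3},\qquad \la^{1/2}\delta\osc\na_y\Gamma\lec\cB^2(\la^{3/2}\delta^2+\la^{5/6}\delta^{3/2})\lec\cB^2.
\end{equation}

\subsubsection{The dispersive estimate}
Let $W^\delta$ and $\Gamma^\delta$ be mollifications in $y$ at scale $\delta$, with an even kernel. For $n\geq2$ we have $|f-f^\delta|+\delta^n|\na^nf^\delta|\lec\delta\osc\na f$. Thus \eqref{scales}, \eqref{W}, and \eqref{Gamma} imply
\begin{equation}\label{moll}
\la\bigl(|W-W^\delta|+\delta^n|\na^nW^\delta|\bigr)+\la^{1/2}\bigl(|\Gamma-\Gamma^\delta|+\delta^n|\na_y^n\Gamma^\delta|\bigr)\lec\tau^{-1}\cB^2,\qquad n\geq2,
\end{equation}
and the same holds for the $\xi$-derivatives of $\Gamma$. Consider the real symbol
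\[
H(t,y,\xi)=W^\delta\cdot\xi-\la^{1/2}\Gamma^\delta(t,y,\xi/\la),
\]
and let $\mathcal S(t,t_0)$ be the unitary propagator of $\p_t+iH^w$ on $L^2(\RR^2)$, where $H^w$ is the Weyl quantization. Following \cite{BC,T}, we divide $[0,T]$ into $O(\tau^{-1})$ intervals $I$ with $|I|\leq\int_I\cB^2dt\leq c\tau$, where $c$ is a small constant. We claim that
\begin{equation}\label{disp}
\|\Pi_j\mathcal S(t_1,t_0)\Pi_j\|_{L^1\to L^\infty}\lec\min\{\la^2,\ \la^{3/2}|t_1-t_0|^{-1}\},\qquad t_0,t_1\in I.
\end{equation}
The first bound is Bernstein's inequality. For the second we use the wave packet argument of Koch and Tataru \cite{KT}. We may assume that $t_0<t_1$ and that $\rho=\la^{-3/4}(t_1-t_0)^{1/2}$ satisfies $100/\la\leq\rho\leq\delta$.

\emph{Rays.} Let $(y_t,\xi_t)$ be the Hamilton flow of $H$ starting at time $t_0$ from $(y,\xi)$, where $\la/5\leq|\xi|\leq5\la$. Along it,
\[
|H_\xi|+\la^{-1}|H_y|+|H_{y\xi}|\lec\cB^2,\qquad |H_{yy}|\lec\tau^{-1}\delta^{-2}\cB^2,\qquad |H_{\xi\xi}|\lec\la^{-3/2}=\tau^{-1}\delta^2.
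\]
Hence $|y_t-y|+\la^{-1}|\xi_t-\xi|\lec c$. The linearized flow gives $\p_\xi\xi_t=I+O(c)$ and
\[
\p_\xi y_{t_1}=\int_{t_0}^{t_1}H_{\xi\xi}\,dt+O(c\rho^2).
\]
We have $\Gamma^\delta=\gamma(\kappa,\cdot)+o(1)$, with all $\xi$-derivatives, and $\kappa$ is uniformly $C^{1/4}$ in $(t,x)$ by \eqref{boot} and \eqref{pbounds}. Therefore
\[
\p_\xi y_{t_1}=-\rho^2\bigl(\gamma_{\xi\xi}(\kappa(t_0,y),\xi/\la)+O(c^{1/4})+o(1)\bigr).
\]
Here $\gamma$ is the fourth root of a positive definite quadratic form, so its Hessian is nondegenerate. For small $c$, the map $\xi\mapsto\rho^{-2}y_{t_1}$ is thus bi-Lipschitz on each of boundedly many balls covering the annulus. It follows that
\begin{equation}\label{spread}
\sup_{y,y'}\int_{\la/5\leq|\xi|\leq5\la}\langle(y'-y_{t_1})/\rho\rangle^{-3}\,d\xi\lec\rho^{-2}.
\end{equation}

\emph{Packets.} Fix a Schwartz function $\phi$ with $\|\phi\|_{L^2}=1$ and Fourier support in the unit ball. Set $\phi_{y,\xi}(y')=\rho^{-1}e^{i\xi\cdot(y'-y)}\phi((y'-y)/\rho)$. Up to a time-dependent phase,
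\[
\mathcal S(t,t_0)\phi_{y,\xi}(y')=\rho^{-1}e^{i\xi_t\cdot(y'-y_t)}f\bigl(t,(y'-y_t)/\rho\bigr),
\]
where $f(t_0)=\phi$ and $\p_tf+i\mathcal R^wf=0$. The symbol $\mathcal R(t,X,\Xi)$ is $H(t,y_t+\rho X,\xi_t+\Xi/\rho)$ minus its first-order Taylor polynomial at $(X,\Xi)=0$. Write
\[
\mathcal R=\mathcal R_1(X)\cdot\Xi+\mathcal R_2,\qquad \mathcal R_1=\rho^{-1}\bigl(W^\delta(y_t+\rho X)-W^\delta(y_t)\bigr).
\]
For $n=1,2$, the function $\mathcal R_n$ vanishes to order $n$ at the origin. By \eqref{W}, \eqref{Gamma}, and \eqref{moll}, its derivatives of order at least $n$ are $O(\mathsf b)$, where
\[
\mathsf b=\tau^{-1}\cB^2+(t_1-t_0)^{-1},\qquad \int_{t_0}^{t_1}\mathsf b\,dt\lec1.
\]
Consequently, every derivative of $\mathcal R$ of positive order is a combination of $1,X,\Xi$ whose coefficients are $O(\mathsf b)$ with all their derivatives. Commuting the equation with monomials in $X$ and $\p_X$, and using the Calder\'on-Vaillancourt theorem, we get $\frac d{dt}\mathcal N_n\lec\mathsf b\,\mathcal N_n$ for $\mathcal N_n=\sum_{|n'|+|n''|\leq n}\|X^{n'}\p_X^{n''}f\|_{L^2}^2$ and every $n$. Thus $f(t_1)$ is bounded in the Schwartz space, and
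\begin{equation}\label{packet}
|\mathcal S(t_1,t_0)\phi_{y,\xi}(y')|\lec\rho^{-1}\langle(y'-y_{t_1})/\rho\rangle^{-3}.
\end{equation}

Now write $\Pi_jf_0=(2\pi)^{-2}\iint\langle f_0,\Pi_j\phi_{y,\xi}\rangle\,\phi_{y,\xi}\,dy\,d\xi$. Only $\la/5\leq|\xi|\leq5\la$ contribute, and
\[
\int\sup_\xi|\langle f_0,\Pi_j\phi_{y,\xi}\rangle|\,dy\lec\rho\|f_0\|_{L^1}.
\]
With \eqref{spread} and \eqref{packet}, this gives $\|\mathcal S(t_1,t_0)\Pi_jf_0\|_{L^\infty}\lec\rho^{-2}\|f_0\|_{L^1}$, which proves \eqref{disp}.

\subsubsection{Conclusion of the proof of \eqref{str}}
Let $\chi_1\in C_c^\infty(\RR^2)$ equal $1$ on a period cell, and set $\Phi=\Pi_j(\chi_1\Psi^*)$. Commuting the operator in \eqref{star} with $\chi_1$ and $\Pi_j$ produces errors $O(\cB^2\Lambda)$ in $L^2$. Since $\Phi$ has frequency $\la$, replacing $W$ and $\Gamma$ by their mollifications costs $O(\tau^{-1}\cB^2\Lambda)$, by \eqref{moll}. Passing to the Weyl quantization adds $\frac12\div W^\delta$ and moves the argument of the kernel from $y$ to $(y+y')/2$, which costs $O(\cB^2\Lambda)$. Therefore, on each interval $I$,
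\[
\|\Phi\|_{L^\infty(I;L^2)}+\|(\p_t+iH^w)\Phi\|_{L^1(I;L^2)}\lec\Lambda.
\]
The time integral of the right side of \eqref{disp} is $O(j\la^{3/2})$. The $TT^*$ argument and Duhamel's formula then give $\|\Pi_j\Phi\|_{L^2(I;L^\infty)}\lec j^{1/2}\la^{3/4}\Lambda$. Summing the squares over the intervals,
\[
\|\Pi_j\Phi\|_{L^2_TL^\infty}\lec j^{1/2}\la^{3/4}\tau^{-1/2}\Lambda=j^{1/2}\delta^{-1}\Lambda.
\]
In the variable $x$, we have $\|(1-\Pi_j^2)\Psi\|_\infty=o(1)\|\Psi\|_\infty$ by \eqref{calc} and \eqref{Psi}. The change of variables and the multiplication by $\chi_1$ commute with $\Pi_j^2$ up to $o(1)$ on $L^\infty$. Using also \eqref{star}, we get $\|\Pi_j\Phi-\chi_1\Psi\|_\infty=o(1)\|\Psi\|_\infty$. Hence $\|\Psi\|_\infty\leq2\|\Pi_j\Phi\|_\infty$ for large $j$. This proves \eqref{str} and completes the proof of existence.

\section{Proof of Theorem~\ref{T1}: u\-nique\-ness}\label{sec_uni}

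Let $(\bar u,\bar p,\bar h)$ be the solution constructed above, with domain $\bar\Omega(t)$, and let $(u,p,h)$ be any solution with the same data. We use a relative energy, which is a variant of the distance functional of \cite{IPTT}. Write $d=x_3-\bar h$, and for $0<d<\bar h$ set
\[
\bar u(x,\bar h+d)=\bar u(x,\bar h),\qquad \bar p(x,\bar h+d)=-\bar p(x,\bar h-d).
\]
Let $\bar D_t=\p_t+\bar u\cdot\na$ and $\bar R=\bar D_t\bar u+\na\bar p+ge_3$, which vanishes in $\bar\Omega$. Above the surface we have $\bar D_td=0$ and $\bar D_t\bar u=-\na\bar p|_{d=0}-ge_3$, and the reflection keeps $\na\bar p$ continuous. Hence \eqref{limit} and the Rayleigh-Taylor condition give, for $|d|\leq d_0$ with $d_0$ small,
\begin{equation}\label{ext}
\bar p\approx-d,\qquad |\na\bar u|\lec\bar\cB,\qquad |\bar R|\lec\bar\cB|d|^{1/2},\qquad |\bar D_t\bar p|\lec\bar\cB|d|.
\end{equation}
As long as $|h-\bar h|\leq d_0$, the quantity
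\[
\mathcal E=\frac12\int_{\Omega(t)}|u-\bar u|^2+\int(1_{\bar\Omega(t)}-1_{\Omega(t)})\,\bar p
\]
is comparable to $\|u-\bar u\|_{L^2}^2+\|h-\bar h\|_{L^2}^2$. With $f=u-\bar u$, we have $D_tf=-\na p+\na\bar p-f\cdot\na\bar u-\bar R$ and $D_t\bar p=\bar D_t\bar p+f\cdot\na\bar p$. When we differentiate $\mathcal E$, the two terms containing $f\cdot\na\bar p$ cancel. Integrating the term with $\na p$ by parts, we are left with
\[
\mathcal E'=-\int_{\Omega(t)\setminus\bar\Omega(t)}\bigl(p\div\bar u+f\cdot\bar R\bigr)-\int_{\Omega(t)}f\cdot(f\cdot\na\bar u)+\int(1_{\bar\Omega(t)}-1_{\Omega(t)})\,\bar D_t\bar p.
\]
Since $|p|\lec h-x_3$, the bounds \eqref{ext} give $\mathcal E'\lec\bar\cB\mathcal E$. Thus $\mathcal E=0$, and by continuity the restriction $|h-\bar h|\leq d_0$ persists on the whole time interval. Hence $h=\bar h$ and $u=\bar u$, and then $p=\bar p$.

\section{Proof of Theorem~\ref{T2}}\label{sec_opt}

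We test the equations against a linear wave packet. Let $0\neq\varphi\in C_c^\infty(\RR^2)$ be real, let $\epsilon>0$ be a small constant, and set $\vartheta_\xi=(g|\xi|\tanh|\xi|)^{1/2}$. For $\la\to\infty$, define the harmonic function
\[
\phi=\epsilon\la^{-7/2}\sum_{\xi\in\mathbb Z^2}\varphi\Bigl(\frac{\xi-\la e_1}{\la^{3/4}}\Bigr)\cos(t\vartheta_\xi)\cos(\xi\cdot x)\frac{\cosh(|\xi|x_3)}{\cosh|\xi|}.
\]
Take $h_0=1$ and $u_0=\na\phi(0)$. Then $\mathsf e=\|u_0\|_{L^2}\approx\epsilon\la^{-9/4}$ and $\|u_0\|_{H^{9/4}}\approx\epsilon$. Also $a_0\geq g$ by the maximum principle, since $p_0+g(x_3-1)$ is superharmonic.

Suppose that solutions exist on $[0,T]$ with $\na h$ uniformly bounded. Conservation of volume and energy gives $\|u\|_{L^2}^2+g\|h-1\|_{L^2}^2=\mathsf e^2$, and so $|h-1|\leq C\la^{-9/8}$ by interpolation. Consider
\[
\mathcal J(t)=\int_{\Omega(t)}(u\cdot\na\phi-\phi_t),\qquad\text{for which}\qquad \mathcal J'=\int_{\Omega(t)}\bigl(\na^2\phi(u,u)-\phi_{tt}-g\p_3\phi\bigr).
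\]
The pressure drops out because $\phi$ is harmonic and $\p_3\phi=0$ on the bottom. The function $\phi_{tt}+g\p_3\phi$ has zero horizontal mean and vanishes at $x_3=1$. Its vertical derivative and $\na^2\phi$ are $O(\epsilon)$ for $x_3\leq1+1/\la$. Hence $|\mathcal J'|\lec\epsilon\mathsf e^2$, and $\mathcal J\geq(1-C\epsilon)\mathsf e^2$ since $\mathcal J(0)=\mathsf e^2$. Similarly,
\[
\Bigl|\int_{\Omega(t)}\phi_t\Bigr|\leq g^{-1/2}\mathsf e\,\|\phi_t|_{x_3=1}\|_{L^2}+o(\mathsf e^2),
\]
and the time average of $\|\phi_t|_{x_3=1}\|_{L^2}^2$ is $(\frac12+o(1))g\mathsf e^2$. Thus, for small $\epsilon$ and large $\la$, the time average of $\int_{\Omega(t)}u\cdot\na\phi$ is at least $\mathsf e^2/10$.

By the Cauchy-Schwarz inequality, the layer $x_3>1-C\la^{-9/8}$ contributes only $o(\mathsf e^2)$ to this integral. On the support of the sum, $t\vartheta_\xi$ differs from an affine function by a symbol that is bounded and smooth at scale $\la^{3/4}$. Poisson summation therefore gives $\|\na\phi(t,\cdot,x_3)\|_{L^1}\lec\epsilon\la^{-5/2}e^{-c\la(1-x_3)}$ for $0\leq x_3\leq1$. Since $\phi$ has horizontal frequency $\la$, the rest of the domain contributes at most $C\epsilon\la^{-9/2-\beta}\|u\|_{C^{1+\beta}}$. We conclude that $\|u\|_{L^1_TC^{1+\beta}}\gtrsim\epsilon T\la^\beta\to\infty$, which proves Theorem~\ref{T2}.

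\end{document}
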